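\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand{\pivot}{\wedge}
\newcommand{\F}{\mathbb F_2}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title{Maximum cliques and independent sets in graph classes\\ excluding a vertex-minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{vertex-minor} of a graph is a graph obtained from it by local complementations and vertex deletions.
We prove that for every graph $H$, a clique and an independent set of maximum weight can be found in polynomial time in graphs with no vertex-minor isomorphic to $H$.
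This proves a conjecture of Geelen. It extends the known results for circle graphs, for graphs with no $W_5$ vertex-minor, and for graphs of bounded rank-width.
The proof uses no structure theorem for vertex-minors.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and have no loops or parallel edges.
A set of vertices is a \emph{clique} if every two of its members are adjacent, and is \emph{independent} if no two are.
Finding a largest clique or a largest independent set is NP-hard, and it is a basic problem to identify the classes of graphs on which these tasks take polynomial time.

We consider classes closed under \emph{vertex-minors}, that is, under deleting a vertex and under complementing the subgraph induced on the neighbors of a vertex.
The two standard examples are the graphs of rank-width at most $k$ and the \emph{circle graphs}, which record the crossings in a set of chords of a circle.
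In both, the chromatic number is bounded by a function of the clique number.
Geelen conjectured that this remains true whenever some graph $H$ is excluded as a vertex-minor. Choi, Kwon, Oum, and Wollan~\cite{CKOW} proved this when $H$ is a wheel $W_n$, and Davies~\cite{Davies} proved it for all $H$.

The two examples also share an algorithmic property.

\begin{theorem}[Gavril~\cite{Gavril}]\label{thm:gavril}
A maximum clique and a maximum independent set of a circle graph can be found in polynomial time.
\end{theorem}

The same holds for graphs of bounded rank-width, by results of Courcelle, Makowsky, and Rotics~\cite{CMR} and Oum and Seymour~\cite{OS}.
Geelen made a second conjecture, which is recorded next to the first in the survey of Scott and Seymour~\cite{SS}.

\begin{conjecture}[Geelen (see~\cite{SS})]\label{conj:geelen}
For every graph $H$, a maximum clique and a maximum independent set can be found in polynomial time in graphs with no $H$ vertex-minor.
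\end{conjecture}

Earlier work gives the following cases.
\begin{enumerate}[(I)]
\item $H$ is a vertex-minor of $W_5$. Geelen~\cite{Geelen} showed that graphs with no $W_5$ vertex-minor decompose along splits into circle graphs and graphs of bounded size. Cunningham~\cite{Cunningham} showed how to optimize over independent sets along such a decomposition.
\item $H$ is a circle graph. Here the graphs with no $H$ vertex-minor have bounded rank-width, by the grid theorem of Geelen, Kwon, McCarty, and Wollan~\cite{GKMW}.
\end{enumerate}
To our knowledge, the conjecture was open even for large wheels.
For general $H$, the graphs with no $H$ vertex-minor exclude some planar graph as an induced minor (see~\cite[Section~8.2]{HIMW}).
Bonnet and Chang proved that this weaker property gives a quasi-polynomial time approximation scheme for independent sets~\cite{BC2}, but that the exact problem can remain NP-hard~\cite{BC1}.

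We prove Conjecture~\ref{conj:geelen} for every $H$, with weights.

\begin{mainthm}
For every graph $H$, there is a polynomial-time algorithm that, given a graph with no $H$ vertex-minor and nonnegative rational weights on its vertices, finds an independent set of maximum weight and a clique of maximum weight.
\end{mainthm}

Thus, unless $\mathrm P=\mathrm{NP}$, these problems take polynomial time on a vertex-minor-closed class exactly when it is not the class of all graphs.
The algorithm is a dynamic program whose states are the components of Boolean combinations of boundedly many neighborhoods.
It also shows that the fractional chromatic number of these graphs can be computed in polynomial time, and that their independent set polytopes have extended formulations of polynomial size (Corollary~\ref{cor:lp}).

McCarty~\cite{McCarty} gave a local structure theorem for graphs with no $H$ vertex-minor, and a global one has been announced by Geelen, McCarty, and Wollan (see~\cite{BGMMW}).
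We use neither these theorems nor the grid theorem. Chord diagrams do not appear in our argument, so it also gives a new proof of Theorem~\ref{thm:gavril}.

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} outlines the proof.
Section~\ref{sec:sep} proves a lemma on separating two sets by few neighborhoods, and Section~\ref{sec:link} proves a linking lemma.
In Section~\ref{sec:manu} we obtain arbitrary vertex-minors from several configurations.
In Section~\ref{sec:bramble} we use this to break every bramble with boundedly many vertices.
Section~\ref{sec:main} contains the algorithm and its analysis.

\section{Preliminaries}\label{sec:prelim}

Let $G$ be a graph and $X\subseteq V(G)$. We write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=N(X)\cup X$. For a vertex $v$ we write $N(v)$ and $N[v]$.
The set $X$ is \emph{connected} if it is nonempty and the induced subgraph $G[X]$ is connected. We identify components with their vertex sets.
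Two disjoint sets are \emph{complete} to each other if all edges between them are present, and \emph{anticomplete} if none is.
The parts of a partition may be empty.

\emph{Local complementation} at a vertex $v$ flips the adjacency of every two distinct neighbors of $v$. The resulting graph is denoted by $G*v$.
Graphs related by a sequence of local complementations are \emph{locally equivalent}, and the \emph{vertex-minors} of $G$ are the induced subgraphs of the graphs locally equivalent to $G$. An \emph{$H$ vertex-minor} is a vertex-minor isomorphic to $H$.
We often use the fact that $(G*v)[X]=G[X]*v$ when $v\in X$.

Let $M$ be the adjacency matrix of $G$ over $\F$.
For an edge $uv$, \emph{pivoting} $uv$ gives the graph $G\pivot uv=G*u*v*u$.
In this graph $u$ and $v$ have exchanged their neighbors outside $\{u,v\}$, and the adjacency of distinct $a,b\notin\{u,v\}$ is flipped if and only if $M_{au}M_{bv}+M_{av}M_{bu}=1$.

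For disjoint $A,B\subseteq V(G)$, let $\rho_G(A,B)=\rk M[A,B]$. Local complementation at a vertex of $A\cup B$ does not change $\rho_G(A,B)$.
Every matrix $M$ satisfies the submodular inequality
\begin{equation}\label{eq:sub}
\rk M[A,B]+\rk M[A',B']\ge \rk M[A\cap A',B\cup B']+\rk M[A\cup A',B\cap B'].
\end{equation}
See Oum~\cite{Oum} for these facts.

A vertex $z$ \emph{distinguishes} two distinct vertices $x,y$ if $z\in\{x,y\}$ or $z$ is adjacent to exactly one of them.
For $Z\subseteq V(G)$, not being distinguished by any vertex of $Z$ is an equivalence relation on $V(G)$. We call its classes the \emph{$Z$-types}. There are at most $2^{\abs Z}+\abs Z$ of them.
We say that $Z$ \emph{separates} $A$ from $B$ if no $Z$-type meets both $A$ and $B$.

A set is \emph{$k$-definable} if it is a union of $Z$-types for some $Z$ with $\abs Z\le k$.
A \emph{$k$-cell} is a connected set $X$ that is separated from $N(X)$ by a set of at most $k$ vertices.
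Equivalently, it is a component of $G[Q]$ for some $k$-definable set $Q$.
So for fixed $k$, an $n$-vertex graph has $O(n^k)$ $k$-definable sets and $O(n^{k+1})$ $k$-cells, and they can be listed in polynomial time.

\medskip
\noindent\textbf{Convention.}
We fix a graph $H$ with $h$ vertices. By adding isolated vertices we may assume $h\ge3$.
From now on, $G$ denotes a graph with no $H$ vertex-minor, and $\rho$ means $\rho_G$.
Constants may depend on $H$, but not on $G$.

\section{Overview of the approach}\label{sec:overview}

The algorithm considers a cell $X$, tries all ways of intersecting it with a definable set, and continues with each component that is again a cell.
We must show that it can follow any given independent set $S$ down to single vertices without deleting a vertex of $S$.
Each step adds vertices to the description of the current set. The difficulty is to keep the descriptions bounded.

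Let $X$ be a $k$-cell. Call a connected subset of $X$ \emph{complex} if it cannot be separated from its neighbors outside $X$ by $k_0$ vertices, where $k_0$ is a constant independent of $k$.
We prove two statements.
\begin{itemize}
\item The number of pairwise anticomplete complex subsets of $X$ is at most polynomial in $k$ (Proposition~\ref{prop:complex}).
\item Every \emph{bramble}, that is, every family of connected sets no two of which are anticomplete, can be broken up using $r$ new vertices in the description, without deleting a vertex of $S$. Here $r$ is also independent of $k$ (Proposition~\ref{prop:bramble}).
\end{itemize}
The second statement allows us to halve the number in the first. After $O(\log k)$ rounds no complex set is left.
The sets that remain can then be described by $k_0+O(\log k)$ vertices, so they are $k$-cells if $k$ is large.

Most of the work is in the second statement. If a bramble cannot be broken, we find a \emph{rake}: a subdivided star whose leaves are highly connected to a part of the graph in which the bramble is still hard to break.
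By induction, local complementations in that part create $H$ minus one vertex.
The rake then allows us to give the center of the star any prescribed neighborhood, which creates $H$.

Several ideas come from earlier work.
Dynamic programming over a polynomial family of connected sets goes back to Bouchitt\'e and Todinca~\cite{BT}, and Gartland and Lokshtanov~\cite{GL} related the size of such families to configurations resembling rakes.
Grohe and Neuen~\cite{GN} described cuts of small rank by components defined from few vertices.
Bousquet, Lagoutte, and Thomass\'e~\cite{BLT} used VC-dimension to separate cliques from independent sets.
Keeping a boundary simple through logarithmically many halving steps is modeled on the coloring of circle graphs by Davies and McCarty~\cite{DM}.
One of our two ways to find a rake uses levelings as in~\cite{CKOW}.

\section{Separation lemma}\label{sec:sep}

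We use the $(p,q)$-theorem for set systems of bounded dual VC-dimension.

\begin{theorem}[Matou\v sek~\cite{Matousek}]\label{thm:pq}
For all integers $m\ge d\ge2$, there is an integer $k$ with the following property.
Let $\mathcal F$ be a family of nonempty subsets of a finite set, such that no $d$ members of $\mathcal F$ have a Venn diagram with all $2^d$ regions nonempty.
Then either some set of at most $k$ elements meets every member of $\mathcal F$, or $\mathcal F$ has $m$ members no $d$ of which have a common element.
\end{theorem}

A set $W\subseteq V(G)$ is \emph{shattered} if each of its subsets equals $N(v)\cap W$ for some $v\in V(G)$.

\begin{lemma}\label{lem:vc}
There is a constant $s$ such that every shattered set in $G$ has at most $s$ vertices.
\end{lemma}
\begin{proof}
By Ramsey's theorem, it suffices to show that no clique or independent set $W$ of size $\binom h2+1$ is shattered.
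Suppose that one is. Name its vertices $w_0$ and $w_e$, where $e$ ranges over the $2$-element subsets of $\{1,\ldots,h\}$.
Choose $z_i$ with $N(z_i)\cap W=\{w_e:i\in e\}$. Since $h\ge3$, the vertices $z_1,\ldots,z_h$ are distinct and lie outside $W$.

Work in the subgraph induced on $W\cup\{z_1,\ldots,z_h\}$. If $W$ is a clique, locally complement at $w_0$. Then delete $w_0$.
Now the only neighbors of $w_{\{i,j\}}$ are $z_i$ and $z_j$, so local complementation at this vertex flips only the pair $z_iz_j$. Hence $G$ has an $H$ vertex-minor, a contradiction.
\end{proof}

\begin{proposition}[Separation lemma]\label{prop:sep}
There are constants $d\ge2$ and $k_0\ge1$ such that the following holds with $m=6hd$.
If disjoint sets $A,B\subseteq V(G)$ are not separated by any set of at most $k_0$ vertices, then there are $m$ pairs in $A\times B$ such that every vertex of $G$ distinguishes fewer than $d$ of them.
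\end{proposition}
\begin{proof}
For $(a,b)\in A\times B$, let $D_{ab}$ be the set of vertices that distinguish $a$ and $b$. A set separates $A$ from $B$ if and only if it meets every $D_{ab}$.
Consider $d$ pairs, and let $W$ be the set of their vertices. The $W$-type of a vertex determines which of the $d$ sets $D_{ab}$ contain it.
By Lemma~\ref{lem:vc} and the Sauer--Shelah lemma, there are at most $(2d+1)^s+2d$ $W$-types.
Choose $d$ so that this number is less than $2^d$, and apply Theorem~\ref{thm:pq}.
\end{proof}

We fix $d$, $m$, and $k_0$ for the rest of the paper.

\begin{corollary}\label{cor:complete}
Let $S$ be an independent set of $G$, and let $A$ be complete to $B$. Then some set of at most $k_0$ vertices separates $A$ from $S$ or separates $B$ from $S$.
\end{corollary}
\begin{proof}
If $v\in A\cap S$, then $\{v\}$ separates $B$ from $S$. So we may assume that $A$, and likewise $B$, is disjoint from $S$.
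Suppose the conclusion fails. Proposition~\ref{prop:sep} gives $m$ pairs $(a_i,s_i)\in A\times S$ and $m$ pairs $(b_j,s_j')\in B\times S$.
If $b_j$ is not adjacent to $s_i$, then $b_j$ distinguishes $a_i,s_i$. Otherwise $s_i$ distinguishes $b_j,s'_j$.
Counting over all $i,j$ gives $m^2<2md$, a contradiction.
\end{proof}

\section{Linking lemma}\label{sec:link}

The next lemma uses high connectivity to change the neighbors of a vertex in a small set $D$, without changing the graph on $D$.
It is a variant of Oum's version of Tutte's linking theorem~\cite{Oum}. The idea of operating on two vertices with the same neighbors in $D$ appears in~\cite{GKMW}.

\begin{lemma}[Linking lemma]\label{lem:link}
Let $F$ be a graph, let $D,Y,U\subseteq V(F)$ be pairwise disjoint, and let $W\subseteq D$.
Call a vertex outside $D$ \emph{odd} if it has an odd number of neighbors in $W$. Suppose that
\begin{itemize}
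\item every vertex of $U$ is odd, and
\item $\rho_F(A,B)>2^{\abs D+1}$ for every partition $(A,B)$ of $V(F)\setminus D$ with $Y\subseteq A$ and $U\subseteq B$.
\end{itemize}
Then by local complementations at vertices outside $D\cup Y$, we can obtain a graph $F'$ with $F'[D]=F[D]$ in which some vertex of $Y$ is odd.
\end{lemma}
\begin{proof}
We first describe an operation. Let $Q=\{x,x'\}$ consist of two vertices outside $D\cup Y$ with the same neighbors in $D$.
\emph{Switching} at $Q$ replaces $F$ by $F\pivot xx'$ if $x$ and $x'$ are adjacent, and by $F*x*x'$ otherwise.
Let $M$ be the adjacency matrix of $F$, where in the nonadjacent case we set $M_{xx}=M_{x'x'}=1$.
Then $M[Q,Q]$ is invertible, and for distinct $a,b\notin Q$, switching adds
\[M[a,Q]\,M[Q,Q]^{-1}M[Q,b]\]
to the adjacency of $a$ and $b$. If $b\in D$, this equals $(M_{ax}+M_{ax'})M_{xb}$.
Hence switching does not change $F[D]$. It changes the parity of a vertex $a\notin D\cup Q$ if and only if $x$ is odd and $a$ is adjacent to exactly one of $x,x'$.

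We use induction on $\abs{V(F)}$. We may assume that no vertex of $Y$ is odd and, by enlarging $U$, that all odd vertices are in $U$.
Let $k=2^{\abs D+1}+1$ and $E=V(F)\setminus(D\cup Y\cup U)$.

Suppose that $\abs E\le2^{\abs D}$. Then $\rho_F(Y,U)\ge\rho_F(Y\cup E,U)-\abs E>2^{\abs D}$.
So two vertices of $U$ have the same neighbors in $D$ and different neighbors in $Y$. Switching at them makes a vertex of $Y$ odd.

We may therefore assume that there is a set $Q\subseteq E$ of two vertices with the same neighbors in $D$. Let $M$ be as above.
If $F-x$ satisfies the hypotheses for some $x\in Q$, we are done by induction.
So for each $x\in Q$, there is a partition $(A_x,B_x)$ of $V(F)\setminus(D\cup\{x\})$ with $Y\subseteq A_x$, $U\subseteq B_x$, and $\rho_F(A_x,B_x)\le k-1$.

We claim that
\begin{equation}\label{eq:overlap}
\rk M[A,B]\ge k+\abs{A\cap B}
\end{equation}
whenever $A\cup B=V(F)\setminus D$, $A\cap B\subseteq Q$, $Y\subseteq A$, and $U\subseteq B$.
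We use induction on the size of $Q'=A\cap B$. If $Q'$ is empty, this is the hypothesis. Otherwise let $x\in Q'$.
The pairs $(A\cap A_x,B\cup B_x)$ and $(A\cup A_x,B\cap B_x)$ satisfy the same conditions, with intersections $Q'\cap A_x$ and $Q'\cap B_x$.
By~\eqref{eq:sub},
\[\rk M[A,B]+(k-1)\ge (k+\abs{Q'\cap A_x})+(k+\abs{Q'\cap B_x})=2k+\abs{Q'}-1.\]
This proves~\eqref{eq:overlap}.

Let $F_1$ be obtained by switching at $Q$ and deleting $Q$. The vertices of $Q$ are not odd, so no parity changes.
Let $(A,B)$ be a partition of $V(F_1)\setminus D$ with $Y\subseteq A$ and $U\subseteq B$. The adjacency matrix of $F_1$ between $A$ and $B$ is the Schur complement of $M[Q,Q]$ in $M[A\cup Q,B\cup Q]$. So
\[\rho_{F_1}(A,B)=\rk M[A\cup Q,B\cup Q]-2\ge k.\]
The lemma follows by applying the induction hypothesis to $F_1$.
\end{proof}

\section{Manufacturing vertex-minors}\label{sec:manu}

\subsection{From anticomplete connected sets}

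Let $n_0=\binom h2\,2^{2^{\binom h2}}$.

\begin{lemma}\label{lem:anticomplete}
Let $F$ be a graph and let $Z\subseteq V(F)$ with $\abs Z=h$.
Suppose that $F-Z$ has $n_0$ pairwise anticomplete connected sets $Y$ with $\rho_F(Y,Z)=h$. Then $F$ has an $H$ vertex-minor.
\end{lemma}
\begin{proof}
We regard graphs on $Z$ as vectors over $\F$ indexed by the $2$-element subsets of $Z$.
For $a,b\in\F^Z$, let $[a,b]$ be the vector whose entry at $\{z,z'\}$ is $a_zb_{z'}+a_{z'}b_z$. This operation is bilinear, and $[a,a]=0$.

Let $Y$ be one of the sets. Call $F'$ \emph{reachable} if it is obtained from $F$ by local complementations at vertices of $Y$.
Let $\Delta(Y)$ be the set of all vectors $F'[Z]+F[Z]$ with $F'$ reachable, and let $\Sigma$ be its span.
For reachable $F'$ and $u\in Y$, let $a(u)\in\F^Z$ be the incidence vector of the neighbors of $u$ in $Z$ in the graph $F'$.

We show that $[a(u),a(v)]\in\Sigma$ for all reachable $F'$ and all $u,v\in Y$, by induction on the distance between $u$ and $v$ in $F'[Y]$.
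If $u=v$, the vector is zero. If $uv$ is an edge, it is the change caused by pivoting $uv$.
Otherwise let $w$ be the neighbor of $u$ on a shortest path to $v$.
Local complementation at $w$ decreases the distance, replaces $a(u)$ by $a(u)+a(w)$, and replaces $a(v)$ by $a(v)+\varepsilon a(w)$ for some $\varepsilon\in\F$.
By induction, $\Sigma$ contains
\[[a(u)+a(w),\,a(v)+\varepsilon a(w)],\qquad [a(u),a(w)],\qquad [a(w),a(v)].\]
So it contains $[a(u),a(v)]$.

In $F$ the vectors $a(u)$ span $\F^Z$. Hence $\Sigma$ is the space of all graphs on $Z$.
By the choice of $n_0$, some $\binom h2$ of the sets $Y$ have the same $\Delta(Y)$.
Local complementations in one set do not affect the edges incident with another, so their effects on $Z$ add up.
Every vector is a sum of at most $\binom h2$ members of $\Delta(Y)$, and thus we can obtain every graph on $Z$.
\end{proof}

\subsection{From complex sets}

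Let $X\subseteq V(G)$. A connected set $Y\subseteq X$ is \emph{complex in $X$} if no set of at most $k_0$ vertices separates $Y$ from $N(Y)\setminus X$.
A single vertex is never complex.

\begin{proposition}\label{prop:complex}
There is a constant $C\ge1$ such that for every $k\ge1$, no $k$-cell $X$ of $G$ contains more than $Ck^m$ pairwise anticomplete sets that are complex in $X$.
\end{proposition}
\begin{proof}
Let $Z_0$ be a set of at most $k$ vertices separating $X$ from $N(X)$. Suppose that there are more than $Ck^m$ such sets $Y_j$.
For each $j$, Proposition~\ref{prop:sep} gives pairs $(x_i^j,y_i^j)\in Y_j\times(N(Y_j)\setminus X)$ for $1\le i\le m$, such that every vertex distinguishes fewer than $d$ of them.
Each pair is distinguished by a vertex of $Z_0$.

Let $n_1=n_0m^h+2h+1$. If $C$ is large enough, then by the pigeonhole principle and Ramsey's theorem we can select $n_1$ of the sets, say $Y_1,\ldots,Y_{n_1}$, and vertices $p_1,\ldots,p_m\in Z_0$ such that for all $i,i'$,
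\begin{itemize}
\item $p_i$ distinguishes $x_i^j,y_i^j$ for all $j$, and whether $p_i$ distinguishes $x_{i'}^j,y_{i'}^j$ does not depend on $j$;
\item each of the statements ``$y_i^j$ has a neighbor in $Y_{j'}$'', ``$y_i^{j'}$ has a neighbor in $Y_j$'', and ``$y_i^j$ is adjacent to $y_{i'}^{j'}$'' holds either for all $j<j'$ or for none.
\end{itemize}

Let $U=\{y_1^1,\ldots,y_m^1\}$. If $\rho(Y_j,U)\ge h$ for all $j>1$, then some $h$-element subset of $U$ and some $n_0$ of the sets contradict Lemma~\ref{lem:anticomplete}.
So $\rho(Y_j,U)<h$ for some $j>1$. Taking a basis of rows, we find fewer than $h$ vertices of $Y_j$ whose neighborhoods cover $N(Y_j)\cap U$.
Each of them is nonadjacent to all $x_i^1$, and so is adjacent to $y_i^1$ for fewer than $d$ indices $i$.
Therefore the first of the three statements holds for fewer than $hd$ indices $i$. Starting from $Y_{n_1}$ instead of $Y_1$, we get the same bound for the second.
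Hence there is a set $I_0$ of at least $4hd$ indices such that $y_i^j$ has no neighbor in $Y_{j'}$ whenever $i\in I_0$ and $j\ne j'$.

For distinct $i,i'\in I_0$, draw an arc from $i$ to $i'$ if $p_i$ distinguishes $x_{i'}^j,y_{i'}^j$, or if $y_i^j$ is adjacent to $y_{i'}^{j'}$ for $j<j'$.
In the latter case $y_i^j$ distinguishes $x_{i'}^{j'},y_{i'}^{j'}$. So all out-degrees are less than $2d$, and the underlying graph is $4d$-colorable.
Choose a set $I\subseteq I_0$ of $h$ indices with no arcs between them.

The sets $Y_j^+=Y_j\cup\{y_i^j:i\in I\}$ are connected and pairwise disjoint.
There is a set $J\subseteq I$ such that for $i,i'\in I$ and $j\ne j'$, the vertices $y_i^j$ and $y_{i'}^{j'}$ are adjacent if and only if $i=i'\in J$. There are no other edges between distinct sets $Y_j^+$.

Discard the sets $Y_j^+$ that contain some $p_i$ with $i\in I$. For $i\in I\setminus J$, let $z_i=p_i$.
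For each $i\in J$, choose a different remaining set $Y_j^+$, let $z_i=y_i^j$, and discard that set.
The set $Z=\{z_i:i\in I\}$ has $h$ elements, and at least $n_0$ sets $Y_j^+$ remain.
Take the subgraph induced on $Z$ and the remaining sets, and let $F$ be obtained from it by locally complementing at every $z_i$ with $i\in J$.

In that subgraph, the neighbors of such a $z_i$ are the vertices $y_i^j$, one in each remaining set, and possibly some vertices $z_{i'}$ with $i'\notin J$.
So in $F$, the remaining sets are connected and pairwise anticomplete. Moreover, for each remaining $j$,
\begin{itemize}
\item if $i\in I\setminus J$, then the neighborhoods of $x_i^j$ and $y_i^j$ in $Z$ differ exactly in $z_i$;
\item if $i\in J$, then $z_i$ is the only neighbor of $y_i^j$ in $\{z_{i'}:i'\in J\}$.
\end{itemize}
Thus $\rho_F(Y_j^+,Z)=h$. By Lemma~\ref{lem:anticomplete}, $G$ has an $H$ vertex-minor, a contradiction.
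\end{proof}

\subsection{From rakes}

A \emph{rake} of order $\ell$ is a graph whose vertex set is the disjoint union of $\{z\}$, $\{t_1,\ldots,t_\ell\}$, $Y=\{y_1,\ldots,y_\ell\}$, and a set $K$, such that the neighbors of each $t_i$ are exactly $z$ and $y_i$.
The edges within $\{z\}\cup Y\cup K$ are arbitrary. We call $z$ the \emph{head}, $K$ the \emph{base}, and the vertices of $Y$ the \emph{feet}.

A \emph{staircase} of width $\ell$ in a graph is a sequence $(z_1,U_1),\ldots,(z_q,U_q)$ such that
\begin{itemize}
\item $z_1,\ldots,z_q$ are distinct vertices, and each $U_i$ is a set of $\ell$ vertices other than these;
\item every vertex of $U_i$ is adjacent to $z_i$ and to none of $z_1,\ldots,z_{i-1}$.
\end{itemize}
We show that a rake can extend a staircase in its base by a vertex with prescribed neighbors.

\begin{lemma}\label{lem:rake}
For all $q\ge0$ and $\ell\ge1$, there is an integer $L=L(q,\ell)\ge3$ with the following property.
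Let $F$ be a rake of order $L$ with head $z$, base $K$, and set of feet $Y$.
Let $(z_1,U_1),\ldots,(z_q,U_q)$ be a staircase of width $L$ in $F[K]$, and let $Z=\{z_1,\ldots,z_q\}$. Suppose that
\begin{equation}\label{eq:linked}
\rho_F(A,B)\ge\abs{B\cap U_i}\quad\text{for all $i$ and all partitions $(A,B)$ of $K\cup Y$ with $Y\subseteq A$.}
\end{equation}
Then for every $Z'\subseteq Z$, there is a graph $F'$ locally equivalent to $F$ such that
\begin{itemize}
\item $F'[Z]=F[Z]$, and the set of neighbors of $z$ in $Z$ is $Z'$;
\item $F'$ has a staircase $(z_1,U_1'),\ldots,(z_q,U_q'),(z,U')$ of width $\ell$ with $U_i'\subseteq U_i$ and $U'\subseteq Y$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\ell_q=\ell+q+3$. For $j=q,\ldots,1$, let $\delta_j=q(\ell_j+2)$ and $\ell_{j-1}=\delta_j+2^{\delta_j+1}+1$. Let $L=\ell_0$.

We perform $q$ rounds of local complementations at vertices of $K$, keeping $F[Z]$ and shrinking the sets $U_i$.
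These operations preserve~\eqref{eq:linked}, and the graph remains a rake.
After round $j$, the staircase will have width $\ell_j$, and there will be $j$ chosen feet whose neighborhoods in $Z$ are linearly independent over $\F$.

In round $j$, choose a nonempty $W\subseteq Z$ in which each of the $j-1$ chosen feet has an even number of neighbors.
Let $i$ be the largest index with $z_i\in W$. Then every vertex of $U_i$ has exactly one neighbor in $W$.
Select a subset of size $\ell_j$ from each of $U_1,\ldots,U_q$. Let $D$ consist of these subsets, the set $Z$, and the chosen feet, so that $\abs D\le\delta_j$.
By~\eqref{eq:linked}, every partition of $(K\cup Y)\setminus D$ with $Y\setminus D$ in one part and $U_i\setminus D$ in the other has rank at least $\ell_{j-1}-\abs D>2^{\abs D+1}$.
Apply Lemma~\ref{lem:link} to the subgraph induced on $K\cup Y$, with the sets $D$, $Y\setminus D$, and $U_i\setminus D$.
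We obtain a foot with an odd number of neighbors in $W$, and the graph on $D$ is unchanged.
Choose this foot, and replace $U_1,\ldots,U_q$ by the selected subsets. This completes round $j$.

Now the neighborhoods of the $q$ chosen feet form a basis of $\F^Z$.
Consider pivoting an edge $t_ay_a$. Among the pairs of other vertices, this flips exactly those formed by $z$ and a neighbor of $y_a$.
Afterwards the neighbors of $y_a$ are exactly $z$ and $t_a$. For $b\ne a$, if one of $t_b,y_b$ had only $z$ and the other as neighbors, then this is still the case.

Pivot $t_ay_a$ for $\ell$ feet $y_a$ that were not chosen, and let $U'$ be the set of these feet.
Then pivot $t_ay_a$ for a suitable subset of the chosen feet, so that the set of neighbors of $z$ in $Z$ becomes $Z'$. The resulting graph is as required.
\end{proof}

\section{Breaking brambles}\label{sec:bramble}

Throughout this section, $S$ is an independent set of $G$.
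For $Z\subseteq V(G)$, a connected set $X$ is \emph{$Z$-good} if every $Z$-type that meets $X$ also meets $S\cap X$.
A $Z$-good set is $Z'$-good for every $Z'\subseteq Z$. If two $Z$-good sets are not anticomplete, then their union is $Z$-good.

\begin{lemma}\label{lem:good}
Let $X$ be a $Z$-good set with $\abs X\ge2$, and let $z\in Z$. If $z$ has no neighbor in $S\cap X$, then $z$ has no neighbor in $X$. Furthermore, $z\notin X$.
\end{lemma}
\begin{proof}
A $Z$-type containing a neighbor of $z$ consists of neighbors of $z$. This proves the first statement.
If $z\in X$, then $z\in S$, because $\{z\}$ is a $Z$-type. By the first statement $z$ has no neighbor in $X$, which is impossible since $X$ is connected.
\end{proof}

By a \emph{bramble} we mean a family of connected sets, each with at least two vertices, no two of which are anticomplete.
The goal of this section is the following.

\begin{proposition}\label{prop:bramble}
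There is a constant $r$ such that for every independent set $S$ and every bramble $\mathcal B$ in $G$, there is a set $Z$ of at most $r$ vertices such that no $Z$-good set contains a member of $\mathcal B$.
\end{proposition}

Fix a bramble $\mathcal B$, and call a connected set \emph{large} if it contains a member of $\mathcal B$. The constants below do not depend on $S$ or $\mathcal B$.

\subsection{The cost of clearing a set}

For $R,Z\subseteq V(G)$, let $\beta(R,Z)$ be the union of all large $Z$-good subsets of $R$.
This set is either empty or itself large and $Z$-good. It can only shrink when $R$ shrinks or $Z$ grows.
For $U\subseteq V(G)$, define
\[\tau_R(U)=\min\{\abs Z:\ Z\subseteq V(G),\ \beta(R,Z)\cap U=\emptyset\},\qquad \tau(R)=\tau_R(R).\]
The minimum exists by Lemma~\ref{lem:good}. Proposition~\ref{prop:bramble} states that $\tau(V(G))\le r$.
Let $g(\ell)=4^\ell k_0$.

\begin{lemma}\label{lem:cost}
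The following hold.
\begin{enumerate}[(a)]
\item If $R\subseteq R'$ and $U\cap R\subseteq U'$, then $\tau_R(U)\le\tau_{R'}(U')$.
\item $\tau_R(U\cup U')\le\tau_R(U)+\tau_{R\setminus U}(U')$.
\item $\tau_R(N[z])\le\tau_R(S\cap N(z))+1$. In particular, $\tau_R(N[z])\le1$ for $z\in S$.
\item If $(A,B)$ is a partition of $R$ with $\rho(A,B)\le\ell$, then $\tau_R(A)\le g(\ell)$ or $\tau_R(B)\le g(\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. For (b), if $\beta(R,Z)$ is disjoint from $U$, then $\beta(R,Z\cup Z')\subseteq\beta(R\setminus U,Z')$ for every $Z'$.
Part (c) follows from Lemma~\ref{lem:good} by adding $z$ to $Z$.

For (d), partition $A$ according to neighborhoods in $B$, and $B$ according to neighborhoods in $A$. Each side has at most $2^\ell$ classes, and two classes on opposite sides are complete or anticomplete.
Apply Corollary~\ref{cor:complete} to each complete pair of classes, and let $Z$ be the union of the resulting sets. Then $\abs Z\le g(\ell)$.
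A $Z$-good subset of $R$ avoids one class of each complete pair, so it contains no edge between $A$ and $B$. Hence $\beta(R,Z)$ is contained in $A$ or in $B$.
\end{proof}

We use (a) and (b) without further mention.
When $\tau(R)$ is large, part (d) orients the cuts of small rank in the manner of a tangle~\cite{RS}. The next definition is the corresponding notion of a well-linked set.
A set $Y\subseteq R$ is \emph{free in $R$} if
\[\rho(A,R\setminus A)\ge\abs{A\cap Y}\quad\text{for every $A\subseteq R$ with $\tau_R(A)\le g(\abs Y)$.}\]
If $Y$ is free in $R$, then every subset of $Y$ is free in every superset of $R$.
Both $\tau$ and freeness always refer to the original graph $G$.

\subsection{Obtaining a free set of private neighbors}

\begin{lemma}\label{lem:private}
Let $T$ and $O$ be disjoint sets of vertices, let $K=O\setminus N(T)$, and suppose that $\tau(K)>3g(\ell)$, where $\ell\ge1$. Then one of the following holds.
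\begin{enumerate}[(i)]
\item There are $t_1,\ldots,t_\ell\in T$ and $y_1,\ldots,y_\ell\in O$ such that $t_i$ is adjacent to $y_j$ if and only if $i=j$, and every $Y\subseteq\{y_1,\ldots,y_\ell\}$ is free in $K\cup Y$.
\item There are $T_1\subseteq T$ and $B\subseteq K$ with $\abs{T_1}<\ell$, $\tau_K(B)>g(\ell)$, and $\rho(O\setminus(N(T_1)\cup B),B)<\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $A\subseteq K$ \emph{small} if $\tau_K(A)\le g(\ell)$.
For $Y\subseteq O\setminus K$ and $A\subseteq K$, let $\varphi(Y,A)=\rho(Y\cup A,K\setminus A)$.
Call $Y$ \emph{linked} if $\varphi(Y,A)\ge\abs Y$ for all small $A$. Subsets of linked sets are linked.

A linked set $Y$ with $\abs Y\le\ell$ is free in $K\cup Y$. Indeed, if $A\subseteq K\cup Y$ and $\tau_{K\cup Y}(A)\le g(\abs Y)$, then $A\cap K$ is small, and so
\[\rho(A,(K\cup Y)\setminus A)\ge\varphi(A\cap Y,A\cap K)\ge\abs{A\cap Y}.\]

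We maintain sets $T_1\subseteq T_2\subseteq T$ and a linked set $Y=\{y_t:t\in T_1\}$ such that
\begin{itemize}
\item $t$ is the only neighbor of $y_t$ in $T_2$, for each $t\in T_1$;
\item if $y\in O\setminus K$ has no neighbor in $T_2$, then $Y\cup\{y\}$ is not linked.
\end{itemize}
Start with $T_1=\emptyset$ and $T_2=T$. While $\abs{T_1}<\ell$ and $T_1\ne T_2$, choose $t\in T_2\setminus T_1$.
If there is $y\in O\setminus K$ whose only neighbor in $T_2$ is $t$ and for which $Y\cup\{y\}$ is linked, then add $t$ to $T_1$ with $y_t=y$. Otherwise remove $t$ from $T_2$.
Both properties are preserved. If the process ends with $\abs{T_1}=\ell$, then (i) holds. So assume that it ends with $T_1=T_2$ and $\abs Y<\ell$.

Call a small set $A$ \emph{tight} if $\varphi(Y,A)=\abs Y$. The empty set is tight.
Let $A$ and $A'$ be tight. Since $A\cap A'$ is small, \eqref{eq:sub} gives $\varphi(Y,A\cup A')\le\abs Y<\ell$.
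By Lemma~\ref{lem:cost}(d), either $A\cup A'$ or its complement in $K$ is small. The complement is not, because $\tau(K)>3g(\ell)$. So $A\cup A'$ is tight.

Hence there is a tight set $A^*$ containing all tight sets. Let $B=K\setminus A^*$. Then $\tau_K(B)>g(\ell)$.
Let $y\in O\setminus K$ have no neighbor in $T_1$. There is a small set $A$ with $\varphi(Y\cup\{y\},A)\le\abs Y$.
This set is tight, and on the columns $K\setminus A$ of the adjacency matrix, the row of $y$ is spanned by the rows of $Y\cup A$.
Therefore, on the columns $B$, it is spanned by the rows of $Y\cup A^*$.
It follows that $\rho(O\setminus(N(T_1)\cup B),B)\le\varphi(Y,A^*)<\ell$, and (ii) holds.
\end{proof}

\subsection{Obtaining a rake}

The following result turns a connected set into the head of a rake.

\begin{lemma}[Choi, Kwon, Oum, and Wollan~{\cite[Lemma~6.4]{CKOW}}]\label{lem:star}
For every $\ell\ge3$, there is an integer $\mu(\ell)$ with the following property.
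Let $F$ be a graph whose vertex set is partitioned into $A$, $U$, and $P$. Suppose that $A$ is anticomplete to $P$, and that $U$ is an independent set of at least $\mu(\ell)$ vertices, each with a neighbor in $P$.
Suppose also that for some $v_0\in P$, each $v\in N(U)\cap P$ is joined to $v_0$ by a path in $F[P]$ that meets $N(U)$ only in $v$.
Then there are $z\in P$, a set $U'\subseteq U$ of size $\ell$, and a graph $F'$ locally equivalent to $F$ such that $F'[A\cup U']=F[A\cup U']$ and $z$ is adjacent in $F'$ to every vertex of $U'$.
\end{lemma}

\begin{lemma}\label{lem:findrake}
For all $\ell\ge3$ and $k\ge0$, there is an integer $r_0(\ell,k)$ with the following property.
If $\tau(R)>r_0(\ell,k)$, then some graph locally equivalent to $G[R]$ has an induced subgraph $F$ that is a rake of order $\ell$, whose base $K$ and set of feet $Y$ satisfy
\[F[K\cup Y]=G[K\cup Y],\qquad \tau(K)>k,\qquad Y\text{ is free in }K\cup Y.\]
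\end{lemma}
\begin{proof}
Choose $\ell'\ge\ell$ so that every graph on $\ell'$ vertices has a clique of size $\ell+1$ or an independent set of size $\mu(\ell)$. Let
\[k'=\max(k,3g(\ell')),\quad c=\ell'+g(\ell')+k'+1,\quad c'=\ell'c+g(\ell'),\quad r_0(\ell,k)=2c'+c+k'.\]
We will apply Lemma~\ref{lem:private} with parameter $\ell'$. When its outcome (ii) holds, Lemma~\ref{lem:cost}(d) gives
\begin{equation}\label{eq:cut}
\tau_{R'}(R'\setminus K)\le g(\ell')\quad\text{for every $R'\supseteq K$ with $\rho(R'\setminus B,B)\le\ell'$,}
\end{equation}
because $\tau_{R'}(B)\ge\tau_K(B)>g(\ell')$.

\medskip
\noindent\textbf{Case 1.} Some $z\in R$ satisfies $\tau_R(N[z])>c$.

Let $T^*=S\cap N(z)\cap R$. Choose a maximal $T\subseteq T^*$ such that $K=R\setminus N[T]$ satisfies $\tau(K)>k'$. This is possible, as $T=\emptyset$ qualifies.
Apply Lemma~\ref{lem:private} to $T$ and $O=R\setminus T$.
If (i) holds, then $z$ is neither in $K$ nor one of the $y_i$, and $T$ is independent. So $z$, $t_1,\ldots,t_\ell$, $y_1,\ldots,y_\ell$, and $K$ induce the required rake in $G$.

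Suppose that (ii) holds. Since $T$ has no neighbor in $B$, we may apply~\eqref{eq:cut} to $R'=R\setminus N[T_1]$.
By Lemma~\ref{lem:cost}(c), we have $\tau_R(N[T_1])\le\ell'$. Hence $\tau_R(R\setminus K)\le\ell'+g(\ell')$.
If $T=T^*$, then Lemma~\ref{lem:cost}(c) gives $\tau_R(N[z])\le c$.
Otherwise let $t\in T^*\setminus T$. By maximality $\tau(K\setminus N[t])\le k'$, so $\tau(K)\le k'+1$ and $\tau(R)\le c$.
Both conclusions contradict the choice of $z$.

\medskip
\noindent\textbf{Case 2.} Every $z\in R$ satisfies $\tau_R(N[z])\le c$.

Choose $v_0\in\beta(R,\emptyset)$. Let $L_i$ be the set of vertices at distance $i$ from $v_0$ in $G[R]$, and let $P_i=L_0\cup\cdots\cup L_i$.
We have $\tau_R(P_1)\le c\le c'$. For large $i$, the set $P_i$ contains $\beta(R,\emptyset)$, and so $\tau_R(P_i)=\tau(R)>c'$.
Thus there is a largest $i\ge1$ with $\tau_R(P_i)\le c'$.
Let $O=R\setminus P_i$. Then $\tau(O)\ge\tau(R)-c'>k'$.
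Choose a maximal $T\subseteq L_i$ such that $K=O\setminus N(T)$ satisfies $\tau(K)>k'$, and apply Lemma~\ref{lem:private}.

Suppose that (ii) holds. Then $\tau_R(N[T_1])\le\ell'c$.
If $T=L_i$, then $P_i$ has no neighbor in $B$, and we may apply~\eqref{eq:cut} to $R'=R\setminus N[T_1]$.
This gives $\tau_R(P_{i+1})\le\tau_R(R\setminus K)\le c'$, contrary to the choice of $i$.
Otherwise let $t\in L_i\setminus T$. By maximality $\tau(K\setminus N[t])\le k'$, so $\tau(K)\le c+k'$.
Applying~\eqref{eq:cut} to $R'=O\setminus N(T_1)$, we get
\[\tau(R)\le\tau_R(P_i)+\tau_R(N[T_1])+\tau_{R'}(R'\setminus K)+\tau(K)\le c'+\ell'c+g(\ell')+c+k'=r_0(\ell,k),\]
again a contradiction.

So (i) holds. If $\ell+1$ of the vertices $t_j$ form a clique, then locally complement at one of them and use it as the head. Together with the other $\ell$, their neighbors $y_j$, and $K$, it induces the required rake.
Otherwise $\mu(\ell)$ of the vertices $t_j$ form an independent set $U$. Let $A=K\cup\{y_1,\ldots,y_{\ell'}\}$ and $P=P_{i-1}$.
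The graph $G[A\cup U\cup P]$ satisfies the hypotheses of Lemma~\ref{lem:star}, using shortest paths to $v_0$.
The resulting $z$ and $U'$, the neighbors $y_j$ of $U'$, and $K$ induce the required rake.
\end{proof}

\subsection{Obtaining a staircase}

\begin{proof}[Proof of Proposition~\ref{prop:bramble}]
Let $V(H)=\{1,\ldots,h\}$. We prove the following by induction on $q$.

\begin{claim}
For $0\le q\le h$ and $\ell\ge1$, there is an integer $r(q,\ell)$ with the following property.
If $\tau(R)>r(q,\ell)$, then some graph locally equivalent to $G[R]$ has a staircase $(z_1,U_1),\ldots,(z_q,U_q)$ of width $\ell$, where each $U_i$ is free in $R$, and $z_iz_j$ is an edge if and only if $ij\in E(H)$.
\end{claim}

The case $q=0$ is trivial. Assume the claim for $q<h$. Let $L=L(q,\ell)$ be given by Lemma~\ref{lem:rake}, and let $r(q+1,\ell)=r_0(L,r(q,L))$.
Suppose that $\tau(R)>r(q+1,\ell)$.
By Lemma~\ref{lem:findrake}, local complementations in $G[R]$ give a rake $F$ of order $L$ with head $z$, base $K$, and set of feet $Y$, where $\tau(K)>r(q,L)$.

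Since $F[K]=G[K]$, the induction hypothesis gives local complementations at vertices of $K$ that create a staircase $(z_1,U_1),\ldots,(z_q,U_q)$ of width $L$ in $K$, as in the claim.
After these operations we still have a rake, and every partition of $K\cup Y$ has the same rank as in $G$.

We verify~\eqref{eq:linked}. The sets $Y$ and $U_i$ have size $L$ and are free in $K\cup Y$.
Let $(A,B)$ be a partition of $K\cup Y$ with $Y\subseteq A$. We may assume that $\rho(A,B)<L$.
Then $\tau_{K\cup Y}(A)>g(L)$, because $Y$ is free. By Lemma~\ref{lem:cost}(d), $\tau_{K\cup Y}(B)\le g(L)$. Since $U_i$ is free, $\rho(A,B)\ge\abs{B\cap U_i}$.

Now apply Lemma~\ref{lem:rake} with $Z'=\{z_i: i\le q,\ i\text{ is adjacent to }q+1\text{ in }H\}$, and let $z_{q+1}=z$.
The sets of the new staircase are subsets of $U_1,\ldots,U_q,Y$, so they are free in $R$. This proves the claim.

As $G$ has no $H$ vertex-minor, we conclude that $\tau(V(G))\le r(h,1)$.
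\end{proof}

\section{Main theorem}\label{sec:main}

Let $C$ and $r$ be given by Propositions~\ref{prop:complex} and~\ref{prop:bramble}. Fix an integer $k$ such that
\begin{equation}\label{eq:k}
k\ge k_0+1+r\lambda,\qquad\text{where }\lambda=\lfloor\log_2(Ck^m)\rfloor+1.
\end{equation}
Every sufficiently large $k$ has this property.

Let $w$ be a nonnegative weight function on $V(G)$. We define a number $f(X)$ for each $2k$-cell $X$, in order of increasing size.
If $X=\{v\}$, let $f(X)=w(v)$. Otherwise let
\begin{equation}\label{eq:dp}
f(X)=\max_Q\ \sum_{X'}f(X'),
\end{equation}
where $Q$ ranges over the $2k$-definable sets with $X\not\subseteq Q$, and $X'$ ranges over those components of $G[X\cap Q]$ that are $2k$-cells. The choice $Q=\emptyset$ is always available.
By induction, $f(X)$ is the weight of an independent subset of $X$.

Let $S$ be an independent set. The \emph{$Z$-pieces} of a set $X$ are its maximal $Z$-good subsets.
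They are pairwise disjoint. They cover $S\cap X$, since each vertex of $S$ forms a $Z$-good set.

\begin{lemma}\label{lem:pieces}
Let $X$ be a connected set that is separated from $N(X)$ by $Z_0$, and let $Z\subseteq V(G)$ satisfy $\abs{Z_0\cup Z}\le2k$.
Then $Z$ separates each $Z$-piece $Y$ of $X$ from $N(Y)\cap X$. Moreover, the $Z$-pieces are $2k$-cells, and $f(X)\ge\sum_Yf(Y)$, where the sum is over all $Z$-pieces of $X$.
\end{lemma}
\begin{proof}
We use induction on $\abs X$. Let $Q$ be the union of the $Z$-types that meet $S\cap X$.
If $X\subseteq Q$, then $X$ is its only $Z$-piece. So assume that $X\not\subseteq Q$.

Let $X'$ be a component of $G[X\cap Q]$. The set $N(X')\cap X$ is disjoint from $Q$, so $Z$ separates it from $X'$.
Hence $Z_0\cup Z$ separates $X'$ from $N(X')$, and $X'$ is a $2k$-cell.
We have $f(X)\ge\sum_{X'}f(X')$, by~\eqref{eq:dp} if $\abs X\ge2$, and because the sum is empty if $\abs X=1$.
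Every $Z$-good subset of $X$ lies in $Q$, so the $Z$-pieces of $X$ are the $Z$-pieces of the sets $X'$.
The lemma follows by applying the induction hypothesis to each $X'$, with $Z_0\cup Z$ in place of $Z_0$.
\end{proof}

\begin{proposition}\label{prop:correct}
For every $k$-cell $X$, the number $f(X)$ is the maximum weight of an independent subset of $X$.
\end{proposition}
\begin{proof}
Let $S$ be an independent set. We prove that $f(X)\ge w(S\cap X)$ by induction on $\abs X$. We may assume that $\abs X\ge2$.
For $Y\subseteq X$, let $\nu(Y)$ be the maximum number of pairwise anticomplete subsets of $Y$ that are complex in $X$.
By Proposition~\ref{prop:complex}, $\nu(X)\le Ck^m<2^\lambda$.

For $i=0,\ldots,\lambda$, we construct a family $\mathcal P_i$ of pairwise disjoint connected proper subsets of $X$, covering $S\cap X$, such that
\begin{enumerate}[(a)]
\item each $Y\in\mathcal P_i$ is separated from $N(Y)\cap X$ by at most $1+ir$ vertices;
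\item $\nu(Y)\le\nu(X)/2^i$ for each $Y\in\mathcal P_i$;
\item $f(X)\ge\sum_{Y\in\mathcal P_i}f(Y)$.
\end{enumerate}
Since $X$ is a $k$-cell, (a) implies that $Y$ is separated from $N(Y)$ by at most $k+1+ir\le2k$ vertices. So $f(Y)$ is defined.

Choose $v\in X$, and let $\mathcal P_0$ be the family of $\{v\}$-pieces of $X$. They are proper subsets by Lemma~\ref{lem:good}, and (a) and (c) hold by Lemma~\ref{lem:pieces}.

Suppose that $\mathcal P_i$ has been constructed for some $i<\lambda$, and let $Y\in\mathcal P_i$.
The connected sets $Y'\subseteq Y$ with $\nu(Y')>\nu(Y)/2$ have at least two vertices each, and no two of them are anticomplete. So they form a bramble, possibly empty.
By Proposition~\ref{prop:bramble}, there is a set $Z$ of at most $r$ vertices such that every $Z$-piece $Y'$ of $Y$ has $\nu(Y')\le\nu(Y)/2$.
Replace each $Y$ by its $Z$-pieces to obtain $\mathcal P_{i+1}$. Then (b) holds. As $k+1+(i+1)r\le2k$, Lemma~\ref{lem:pieces} gives (a) and (c).

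Let $Y\in\mathcal P_\lambda$. Then $\nu(Y)=0$, so $Y$ is not complex in $X$. Thus at most $k_0$ vertices separate $Y$ from $N(Y)\setminus X$.
By (a) and~\eqref{eq:k}, $Y$ is a $k$-cell. It is smaller than $X$, so the induction hypothesis and (c) give
\[f(X)\ge\sum_{Y\in\mathcal P_\lambda}f(Y)\ge\sum_{Y\in\mathcal P_\lambda}w(S\cap Y)=w(S\cap X).\qedhere\]
\end{proof}

\begin{theorem}\label{thm:main}
For every graph $H$, there is a polynomial-time algorithm that, given a graph with no $H$ vertex-minor and nonnegative rational weights on its vertices, finds an independent set of maximum weight and a clique of maximum weight.
\end{theorem}
\begin{proof}
Let $G$ be the input graph. List all $2k$-definable sets and all $2k$-cells, and evaluate~\eqref{eq:dp}, storing with each cell $X$ an independent subset of weight $f(X)$.
Since $k$ depends only on $H$, this takes polynomial time.
Every component of $G$ is a $k$-cell. By Proposition~\ref{prop:correct}, the union of the sets stored with the components is an independent set of maximum weight.

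The cliques of $G$ containing a vertex $v$ are the sets $I\cup\{v\}$, where $I$ is an independent set of $(G*v)[N(v)]$.
This graph is a vertex-minor of $G$, so it has no $H$ vertex-minor. Running the first algorithm on it for every $v$ gives a clique of maximum weight.
\end{proof}

Recall that the \emph{independent set polytope} of a graph is the convex hull of the incidence vectors of its independent sets.

\begin{corollary}\label{cor:lp}
For every graph $H$, the fractional chromatic number of a graph $G$ with no $H$ vertex-minor can be computed in polynomial time.
Moreover, the independent set polytope of $G$ is a projection of a polyhedron described by polynomially many linear inequalities.
\end{corollary}
\begin{proof}
Let $P$ be the set of all $w\in\mathbb R_{\ge0}^{V(G)}$ for which every independent set has weight at most $1$.
Introduce a variable $f_X\ge0$ for each $2k$-cell $X$. Impose $f_{\{v\}}\ge w(v)\ge0$ for each vertex $v$, and $f_X\ge\sum_{X'}f_{X'}$ for each $X$ and $Q$ in~\eqref{eq:dp}. Finally, require the sum of $f_X$ over the components $X$ of $G$ to be at most $1$.

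Every solution satisfies $f_X\ge f(X)$. So by Proposition~\ref{prop:correct}, this system of polynomial size has projection $P$.
The fractional chromatic number is the maximum of $w(V(G))$ over $P$, and can be found by linear programming.
The independent set polytope consists of the vectors $x\ge0$ with $\max_{w\in P}w\cdot x\le1$. Replacing this maximum by the dual linear program gives the required polyhedron.
\end{proof}

\end{document}
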